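\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Line singularities of liquid crystals]
{Line singularities of liquid crystals in the three-dimensional Oseen--Frank model}
\author{Claude}
\date{Autonomous unpublished manuscript}

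\begin{abstract}
We describe how the Oseen--Frank energy concentrates in three dimensions, for
arbitrary positive Frank constants. The first part treats equilibria. Energy is
lost only on a closed rectifiable set of finite length, and the stress carried by
this set is a pure tension along its tangent, however anisotropic the material is.
Where the limiting director is regular, the lines are straight and their tension is
constant. The second part treats the liquid crystal flow, whose concentration lines
satisfy an inequality of Brakke type. These results extend the blow-up theory of Lin
and Lin--Wang for harmonic maps to a setting with no known monotonicity formula.
Finally, we prove partial regularity for minimizers of the relaxed energy of
Giaquinta, Modica and Sou\v cek.
\end{abstract}

\subjclass[2020]{35J50, 35K55, 49Q15, 76A15}
\keywords{Oseen--Frank energy, line singularities, liquid crystal flow, relaxed energy}
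\maketitle

\section{Introduction}

Nematic liquid crystals are named after the threads which are seen in them under a
microscope. The Oseen--Frank theory accounts for such threads only indirectly. Hardt,
Kinderlehrer and Lin \cite{HKL1,HKL2} proved that the singular set of an energy
minimizer has dimension less than one, so a minimizer carries no lines. Lines enter
the theory in two other ways. The energy of a sequence of equilibria, or of flows, can
concentrate along curves. Curves are also among the unknowns of the relaxed energy,
which was introduced by Bethuel, Brezis and Coron \cite{BBC} for harmonic maps and by
Giaquinta, Modica and Sou\v cek \cite{GMS2} for liquid crystals.

For equal elastic constants there is a structure theory in both cases. Lin \cite{L}
proved that stationary harmonic maps concentrate on rectifiable sets of codimension
two. Lin and Wang \cite{LW} showed that for the heat flow these sets follow a
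generalized Brakke flow. Partial regularity for the relaxed Dirichlet energy is due to
Giaquinta, Modica and Sou\v cek \cite{GMS1}. A basic tool in this theory is the
monotonicity formula. No such formula is known for general Frank constants, an obstacle
singled out by Lin and Liu \cite{LL}. For minimizers it can often be avoided; see
Luckhaus \cite{Lu}, Contreras and Lamy \cite{CL}, and the recent boundary regularity
theorem of Dai, Fu, Wang and Wang \cite{DFWW}. Hong and Xin \cite{HX} constructed the
Oseen--Frank flow in the plane, where energy concentrates at points. Hong \cite{Ho}
proved partial regularity for a modified relaxed energy, in which the line tension is
reduced. The same question for the relaxed energy itself is listed as open in \cite{HX}.

Let $\Omega\subset\R^3$ be open, let $k_1,k_2,k_3>0$ and put $a=\min\{k_1,k_2,k_3\}$.
Up to a null Lagrangian, the Oseen--Frank energy of $u:\Omega\to S^2$ is
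$E(u;\Omega)=\int_\Omega W(u,\nabla u)\,dx$, where
\begin{equation}\label{W}
\begin{split}
W(u,\nabla u)={}&a|\nabla u|^2+(k_1-a)(\dv u)^2\\
&+(k_2-a)(u\cdot\curl u)^2+(k_3-a)|u\times\curl u|^2 .
\end{split}
\end{equation}
Thus $W(u,p)$ is a quadratic form in $p$ and $a|p|^2\le W(u,p)\le C|p|^2$. The
Ericksen stress is
\begin{equation}\label{T}
T_{\alpha\beta}(u,p)=W(u,p)\,\delta_{\alpha\beta}-p^i_\alpha W_{p^i_\beta}(u,p),
\qquad \tr T=W .
\end{equation}
It is not symmetric in general, and its divergence is taken in the second index. We
abbreviate $W(u,\nabla u)$ and $T(u,\nabla u)$ to $W(u)$ and $T(u)$, and set
$\Theta(x,r)=r^{-1}E(u;B_r(x))$.

A map $u\in H^1_{loc}(\Omega;S^2)$ has \emph{molecular field} $h\in L^2(\Omega;\R^3)$
if $h\cdot u=0$ and
\begin{equation}\label{EL}
\int_\Omega \big(W_p(u,\nabla u):\nabla\phi+W_u(u,\nabla u)\cdot\phi+h\cdot\phi\big)\,dx=0
\end{equation}
for all compactly supported $\phi\in H^1\cap L^\infty$ with $\phi\cdot u=0$. The field
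$h$ is determined by $u$. Equilibria are the maps with $h=0$, and the liquid crystal
flow of \cite{HX} is
\begin{equation}\label{flow}
\partial_tu=h .
\end{equation}
Let $\Sing u$ be the set of points with no neighbourhood on which $u\in H^2$. Away
from $\Sing u$, differentiation of \eqref{T} gives
\begin{equation}\label{stat}
\dv T(u)=-h\cdot\nabla u .
\end{equation}

Fix $\e_*>0$. We call $u$ \emph{admissible} if it has a molecular field, \eqref{stat}
holds in $\Omega$ in the sense of distributions, and
\begin{equation}\label{R}
\liminf_{r\to0}\Theta(x,r)\ge\e_*\qquad\text{for every }x\in\Sing u .
\end{equation}
The main examples are smooth solutions of \eqref{EL}, stable or not. For a suitable
$\e_*$, energy minimizers are admissible as well (see the Appendix). Unless stated
otherwise, the constants in our results depend only on $k_1,k_2,k_3$ and $\e_*$.

Our first result is the following structure theorem.

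\begin{thmA}
Let $u_k$ be admissible in $\Omega$, with molecular fields $h_k$, and suppose that
$E(u_k;\Omega)+\|h_k\|_{L^2}^2$ is bounded. Along a subsequence, $u_k\wto u$ in
$H^1_{loc}$ and $h_k\wto h$ in $L^2$, and there is a relatively closed, countably
$1$-rectifiable set $\Sigma\subset\Omega$ of finite length, with unit tangent $\tau$,
such that the following hold.
\begin{enumerate}
\item[(i)] The map $u$ has molecular field $h$. On each compact subset of
$\Omega\setminus\Sigma$, the maps $u_k$ are bounded in $H^2$ for large $k$.
\item[(ii)] $W(u_k)\,dx\wto W(u)\,dx+\nu$, where $\nu=\theta\,\HH\res\Sigma$ and
$\theta\ge\theta_0$ for a constant $\theta_0>0$.
\item[(iii)] $T(u_k)\,dx\wto T(u)\,dx+\tau\otimes\tau\,\nu$. Moreover,
\begin{equation}\label{balance}
\dv\big(T(u)+\tau\otimes\tau\,\nu\big)=-h\cdot\nabla u+H\nu
\end{equation}
for a vector field $H$ with
$\|h\|_{L^2}^2+a\int|H|^2d\nu\le\liminf\|h_k\|^2_{L^2}$.
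\item[(iv)] In $\Omega\setminus\Sing u$, the field $H$ is the generalized curvature of
the varifold $(\Sigma,\theta)$. If $h_k\to h$ in $L^2$, in particular for equilibria,
then $H=0$. In that case, apart from a relatively closed set of zero length,
$\Sigma\setminus\Sing u$ is locally a straight segment on which $\theta$ is constant.
\end{enumerate}
\end{thmA}

Concentration does occur, for every choice of the Frank constants (see the Appendix).
For $k_1=k_2=k_3$ and $h_k=0$, Theorem A belongs to the theory of \cite{L}, where the
form of the stress comes from the monotonicity formula. For unequal constants, one
might expect the tension of a line to depend on its angle with the director, and the
force it carries to be oblique to it. By (iii) the force is never oblique, and by (iv)
the tension does not change along a segment of an equilibrium line. The reason is
frame indifference. For the density $|p|^2+|pe|^2$ with a fixed vector $e$, which is
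not frame indifferent, the force is parallel to $(I+e\otimes e)^{-1}\tau$ instead.

Next we consider the flow \eqref{flow}.

\begin{thmB}
Let $u_k$ be smooth solutions of \eqref{flow} in $\Omega\times[0,t_0]$ such that
$\sup_tE(u_k(t);\Omega)+\iint|\partial_tu_k|^2$ is bounded. Along a subsequence, $u_k$
converges to a weak solution $u$ of \eqref{flow}, and for every $t$
\[
W(u_k(t))\,dx\wto\mu_t=W(u(t))\,dx+\nu_t .
\]
For almost every $t$ we have $\nu_t=\theta_t\,\HH\res\Sigma_t$, where
$\theta_t\ge\theta_0$ and $\Sigma_t\supset\Sing u(t)$ is a relatively closed,
countably $1$-rectifiable set of finite length. There are vector fields
$H,V\in L^2(d\nu_t\,dt)$ such that, for almost every $t$,
\begin{equation}\label{balt}
\dv\big(T(u)+\tau\otimes\tau\,\nu_t\big)=-\partial_tu\cdot\nabla u+H\nu_t .
\end{equation}
Furthermore, for $0\le t_1<t_2\le t_0$ and $0\le\phi\in C^1_c(\Omega)$,
\begin{equation}\label{brakke}
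\begin{split}
\mu_{t_2}(\phi)-\mu_{t_1}(\phi)\le{}&-\int_{t_1}^{t_2}\!\!\int
\big(\phi|\partial_tu|^2+\partial_tu^i\,W_{p^i_\alpha}\nabla_\alpha\phi\big)\,dx\,dt\\
&+\int_{t_1}^{t_2}\!\!\int\big(V\cdot\nabla\phi-c\,\phi\,(|H|^2+|V|^2)\big)\,d\nu_t\,dt
\end{split}
\end{equation}
with a constant $c>0$.
\end{thmB}

The field $V$ is the velocity with which the concentrated energy is transported. For
equal constants $V=2aH$, and \eqref{brakke} is the inequality of \cite{LW} up to the
value of $c$. A version of \eqref{balt} for arbitrary initial data is given in the
Appendix.

Our last result concerns the relaxed energy. For $u\in H^1(\Omega;S^2)$ let
\[
D(u)=(u\cdot\nabla_2u\times\nabla_3u,\ u\cdot\nabla_3u\times\nabla_1u,\
u\cdot\nabla_1u\times\nabla_2u).
\]
We regard an integer rectifiable $1$-current of finite mass as a vector measure
$L=n\tau\,\HH\res S$, with integer multiplicity $n\ge1$ on the rectifiable set $S$. We
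call $(u,L)$ a \emph{pair} if $\dv(D(u)\,dx+4\pi L)=0$ in $\Omega$. Pairs represent
the Cartesian currents of \cite{GMS2}, and the relaxed energy has the form
\begin{equation}\label{F}
F(u,L)=E(u;\Omega)+\gamma\,|L|(\Omega),
\end{equation}
where $\gamma>0$ is determined by the Frank constants. The value of $\gamma$ plays no
role below.

\begin{thmC}
Let $\gamma>0$, and let $(u,L)$ minimize $F$ among the pairs which agree with it
outside a compact subset of $\Omega$. Then $u$ is real analytic outside a relatively
closed, countably $1$-rectifiable set $\Sigma\supset\Omega\cap\spt L$, and
\[
\HH(\Sigma\setminus S)=0,\qquad \HH(\Sigma)\le|L|(\Omega).
\]
In $\Omega\setminus\Sing u$, the current $L$ is a locally finite sum of straight
segments.
\end{thmC}

Theorems A and B need a small energy estimate, which for harmonic maps follows from
monotonicity \cite{Sc}. We derive it from the stress identity alone. If it failed,
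rescaled limits would contain networks of lines in equilibrium. Starting from a line
of nearly least tension, we produce a network in a half-space which has too little
mass to cross the planes parallel to the boundary twice. Force balance, however,
requires two crossings. Once the estimate is known, rectifiability follows from
Smirnov's decomposition of vector fields into curves \cite{Sm}. The direction of the
force then follows from Ericksen's balance of angular momentum \cite{Er}, by which the
skew part of $T$ is weakly continuous along solutions.

The principle that a divergence constraint yields rectifiability is taken from
\cite{DDG,ADHR}. Bethuel \cite{B} obtained straight concentration lines without a
monotonicity formula for planar Allen--Cahn systems, and the stress tensor replaces
monotonicity in a different way in \cite{DFWW}. The proof of Theorem C is a comparison
argument in the manner of \cite{HKL1,Lu,GMS1}.

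All our results are interior. We do not obtain a closed law relating $V$ to $H$, and
we do not know whether $\Sing u$ has zero length in Theorems A and C. We also do not
settle whether the singularities of minimizers are isolated, or whether the
three-dimensional Ericksen--Leslie system has partially regular solutions for all
data.

Section 2 contains the small energy estimate. Theorems A, B and C are proved in
Sections 3, 4 and 5. The Appendix gives an example of concentration and treats the
time-discrete flow.

\section{A small energy estimate}

We use the standard density theorems and the coarea formula for rectifiable sets (see
\cite{Si}). In particular, if $f\in L^1_{loc}$, then $r^{-1}\int_{B_r(x)}|f|\to0$ for
$\HH$-almost every $x$. Hence $\HH(\Sing u)=0$ for admissible $u$.

The following observation will be used several times. Let $v_k\to v$ almost
everywhere, with $|v_k|=1$, and let $q_k\wto q$ in $L^2_{loc}$. Since $W$ and $T$ are
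quadratic in $p$, along a subsequence
\begin{equation}\label{split}
W(v_k,q_k)\,dx\wto W(v,q)\,dx+\nu,\qquad T(v_k,q_k)\,dx\wto T(v,q)\,dx+\sigma,
\end{equation}
where $\nu$ and $\sigma$ are the limits of $W(v_k,q_k-q)\,dx$ and $T(v_k,q_k-q)\,dx$.
Therefore
\begin{equation}\label{sn}
\nu\ge0,\qquad|\sigma|\le C\nu,\qquad\tr\sigma=\nu .
\end{equation}

\begin{lemma}\label{rect}
Let $U\subset\R^3$ be open and let $Z\subset U$ be relatively closed with locally
finite length. Let $\nu,\sigma$ be Radon measures concentrated on $Z$ which satisfy
\eqref{sn}. Assume that $\dv(G\,dx+\sigma)$ is a Radon measure for some
$G\in L^1_{loc}$, and that
\[
\liminf_{r\to0}r^{-1}\nu(B_r(y))\ge c_0>0\qquad\text{for $\HH$-almost every }y\in Z.
\]
Then $Z$ is countably $1$-rectifiable. If $\tau$ is its unit tangent, there is a
vector field $\xi$ such that
\[
\sigma=\xi\otimes\tau\,\HH\res Z,\qquad\nu=\theta\,\HH\res Z,\qquad
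\theta=\xi\cdot\tau\ge c_0/2 .
\]
\end{lemma}

\begin{proof}
Let $m$ be a row of $G\,dx+\sigma$, multiplied by a cut-off function. Then $m$ and
$\dv m$ are finite measures on $\R^3$. Smirnov's theorem \cite{Sm} states that such an
$m$ can be written as
\[
m=\int[\Gamma]\,d\pi(\Gamma),\qquad |m|=\int|[\Gamma]|\,d\pi(\Gamma),
\]
where $\pi$ is a measure on Lipschitz curves and $[\Gamma]=\Gamma_\#(\Gamma'\,dt)$.

Split $Z$ into a countably rectifiable part $Z'$ and a purely unrectifiable part. Each
$[\Gamma]$ vanishes on the second part and on $\HH$-null sets. On $Z'$ it is parallel
to the tangent $\tau$ of $Z'$. The same is then true of $m$. As $Z$ has zero Lebesgue
measure, we obtain $\sigma=\xi\otimes\tau\,\HH\res Z'$ and
$\nu=(\xi\cdot\tau)\,\HH\res Z'$. Finally, $\nu(B_r(y))/2r$ tends to $\xi\cdot\tau$ at
$\HH$-almost every point of $Z'$, and to $0$ at $\HH$-almost every other point. Hence
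$\HH(Z\setminus Z')=0$ and $\theta\ge c_0/2$.
\end{proof}

We first treat the case in which the energy is small on all scales.

\begin{lemma}\label{morrey}
There is $\e_1\in(0,\e_*)$ with the following property. If $u$ is admissible in
$B_{2r}(x)$ and $\Theta(y,s)\le\e_1$ for all $y\in B_r(x)$ and $s\le r$, then
\[
\int_{B_{r/2}(x)}|\nabla^2u|^2\le C\int_{B_r(x)}\big(r^{-2}|\nabla u|^2+|h|^2\big).
\]
\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$. By \eqref{R}, $u\in H^2_{loc}(B_1)$. So $h$ is the part of
$\dv W_p-W_u$ orthogonal to $u$. Since $u\cdot\Delta u=-|\nabla u|^2$,
\[
|\dv W_p\cdot\Delta u-h\cdot\Delta u|\le C|\nabla u|^2(|\nabla^2u|+|\nabla u|^2).
\]
By \eqref{W},
\[
\nabla_\beta W_{p^i_\alpha}\,\nabla^2_{\alpha\beta}u^i\ge
2a|\nabla^2u|^2-C|\nabla u|^2|\nabla^2u| .
\]
Let $\eta\in C_c^\infty(B_1)$. Integrating by parts twice in
$\int\eta^2\dv W_p\cdot\Delta u$ and using Young's inequality, we get
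\begin{equation}\label{cacc}
\int\eta^2|\nabla^2u|^2\le C\int\eta^2(|\nabla u|^4+|h|^2)+C\int|\nabla\eta|^2|\nabla u|^2 .
\end{equation}

We estimate the quartic term by Hedberg's argument \cite{He}. Let $g=\zeta\nabla u$,
where $\zeta\in C^\infty_c(B_1)$ and $0\le\zeta\le1$. By hypothesis, the mean of $|g|$
over any ball of radius $\rho$ is at most $C\sqrt{\e_1}/\rho$. With $M$ the maximal
function, it follows that almost everywhere
\[
|g|\le C\rho\,M(\nabla g)+C\sqrt{\e_1}/\rho\qquad\text{for all }\rho>0 .
\]
Thus $|g|^2\le C\sqrt{\e_1}\,M(\nabla g)$, and $\int|g|^4\le C\e_1\int|\nabla g|^2$.

For $\frac12\le s<t\le\frac34$, choose $\eta=1$ on $B_s$ and $\zeta=1$ on $\spt\eta$,
both supported in $B_t$. Then \eqref{cacc} gives
\[
\int_{B_s}|\nabla^2u|^2\le C\e_1\int_{B_t}|\nabla^2u|^2
+\frac C{(t-s)^2}\int_{B_1}|\nabla u|^2+C\int_{B_1}|h|^2 .
\]
For $C\e_1\le\frac12$, the usual iteration lemma \cite[Chapter V]{G} completes the
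proof.
\end{proof}

\begin{theorem}\label{eps}
There is $\e_0>0$ such that, if $u$ is admissible in $B_r(x)$ and
\[
\Theta(x,r)+r\int_{B_r(x)}|h|^2\le\e_0,
\]
then $u\in H^2(B_{r/8}(x))$ and
\[
\int_{B_{r/8}(x)}|\nabla^2u|^2\le C\int_{B_r(x)}\big(r^{-2}|\nabla u|^2+|h|^2\big).
\]
\end{theorem}

\begin{proof}
Admissibility and the hypothesis are invariant under scaling, so let $B_r(x)=B_1$.
Call a ball $B_s(z)$ a \emph{core} if $\Theta(z,s)>\e_1$. A sequence of balls
\emph{shrinks to} $y$ if the centres tend to $y$ and the radii tend to $0$. Since
$\Theta(z,s)\le Cs\|\nabla u\|^2_{L^6(B_s(z))}$,
\begin{equation}\label{nocore}
\text{cores of a fixed map $u$ can shrink only to points of }\Sing u .
\end{equation}
By Lemma \ref{morrey}, it suffices to exclude cores with centre in $B_{1/4}$ and radius
at most $\frac14$. Suppose that admissible maps $u_k$ have such cores, while
\[
\int_{B_1}\big(W(u_k)+|h_k|^2\big)\le\delta_k^2,\qquad\delta_k\to0 .
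\]

\smallskip\noindent
\emph{Step 1. A lower density bound.} Call $B_r(z)\subset B_1$ \emph{light} if
$\Theta(z,r)\le\delta_k$ and $z$ is the centre of a core of radius at most $r$. For
large $k$ there is a light ball of radius $\frac14$ with centre in $B_{1/4}$. From a
light ball $B_r(z)$, pass to a light ball $B_{r'}(z')$ with $r'\le r/2$ and
$|z'-z|<r/4$, as long as there is one.

This process stops. Otherwise the balls $B_{r_j}(z_j)$ shrink to a point $z$ with
$|z-z_j|\le r_j/2$. Then $\Theta(z,r_j/2)\le2\delta_k<\e_*$ for all $j$, which
contradicts \eqref{R} and \eqref{nocore}.

Rescale the last ball to $B_1$ and keep the notation. Now $0$ is the centre of a core
contained in $B_1$,
\begin{equation}\label{small}
\int_{B_1}W(u_k)\le\delta_k,\qquad\int_{B_1}|h_k|^2\le\delta_k^2,
\end{equation}
and
\begin{equation}\label{lower}
\Theta(z,r)>\delta_k\quad\text{whenever $B_s(z)$ is a core, $z\in B_{1/4}$ and }
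s\le r\le\tfrac12 .
\end{equation}

\smallskip\noindent
\emph{Step 2. Normalized limits.} Let $U$ be a ball, an open half-space or $\R^3$.
Consider, along a subsequence, maps $v_k(y)=u_k(x_k+r_ky)$ with $0<r_k\le1$. We
require that for every compact $K\subset U$ we have $x_k+r_kK\subset B_{1/4}$ for large
$k$, and that the measures
\[
\mu_k=\delta_k^{-1}W(v_k)\,dy
\]
are bounded on $K$. The molecular field of $v_k$ has $L^2$ norm at most $\delta_k$.

Let $b_k$ be the mean of $v_k$ over a fixed ball compactly contained in $U$. Along a
further subsequence, $v_k\to b\in S^2$ almost everywhere and
$w_k=(v_k-b_k)/\sqrt{\delta_k}\wto w$ in $H^1_{loc}(U)$, with $b\cdot\nabla w=0$. By
\eqref{split} we may assume that
\[
\mu_k\wto\mu=W(b,\nabla w)\,dy+\nu,\qquad
\delta_k^{-1}T(v_k)\,dy\wto T(b,\nabla w)\,dy+\sigma .
\]
By compactness of Kuratowski convergence, we may also assume that if cores of a
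subsequence of the $v_k$ shrink to $y\in U$, then so do cores of the whole sequence.
Let $Z$ be the relatively closed set of these points $y$. We call $(\mu,\nu,\sigma,Z)$
a \emph{limit}. We claim that every limit satisfies
\begin{equation}\label{limit}
\begin{gathered}
\dv\sigma=0,\qquad Z=\spt\nu\ \text{ is countably $1$-rectifiable},\\
\sigma=\xi\otimes\tau\,\HH\res Z,\qquad\nu=\theta\,\HH\res Z,\qquad
\theta=\xi\cdot\tau\ge\tfrac12 .
\end{gathered}
\end{equation}

Let $\psi\in C_c^\infty(U;b^\perp)$. Test \eqref{EL} for $v_k$ with
$\psi-(\psi\cdot v_k)v_k$ and divide by $\sqrt{\delta_k}$. The terms which are
quadratic in $\nabla v_k$, and the term with the molecular field, are
$O(\sqrt{\delta_k})$. Hence $\int W_p(b,\nabla w):\nabla\psi=0$. This is an elliptic
system with constant coefficients, so $w$ is smooth and $\dv T(b,\nabla w)=0$. By
\eqref{stat}, $\delta_k^{-1}\dv T(v_k)\to0$ in $L^1_{loc}$. Therefore $\dv\sigma=0$.

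Cores contained in a fixed compact subset of $U$ have radius $O(\delta_k)$. So if
$\overline{B_{2\rho}(y)}\subset U\setminus Z$, then for large $k$ no core of radius at
most $\rho$ is centred in $B_\rho(y)$. By Lemma \ref{morrey}, $w_k$ is bounded in
$H^2(B_{\rho/2}(y))$. Thus $\nu$ is concentrated on $Z$. If $y\in Z$, then
\eqref{lower} gives $\mu(\overline{B_\rho(y)})\ge\rho$ for small $\rho$. Since $w$ is
smooth, $\liminf\rho^{-1}\nu(B_\rho(y))\ge1$. Hence $Z=\spt\nu$ has locally finite
length, and Lemma \ref{rect} gives \eqref{limit}.

\smallskip\noindent
\emph{Step 3. A line of nearly least tension.} The choice $x_k=0$, $r_k=1$,
$U=B_{1/4}$ gives a limit with $0\in Z$. We may therefore define
\[
\theta_*=\inf\{\operatorname*{ess\,inf}_Z\theta:\ \text{limits with }Z\neq\emptyset\}
\in[\tfrac12,\infty).
\]
Choose a limit and a point at which $\nu$ has an approximate tangent line of
multiplicity $\theta_1<\frac43\theta_*$. Blowing up at this point and taking a diagonal
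sequence, we obtain a limit on $\R^3$ for which $Z$ is a line and
$\mu=\theta_1\HH\res Z$. Let $v_k$ and $\mu_k$ belong to this limit. Choose orthonormal
coordinates $y=(y',y_3)$ in which the line is the $y_3$-axis.

Let $D$ be the open unit disc in $\R^2$ and put $\beta=\frac53\theta_*$. By the rising
sun lemma, the set of $s\in(0,1)$ such that
\[
\mu_k(D\times(s,s'))>\beta(s'-s)\qquad\text{for some }s'\in(s,1]
\]
has measure at most $\mu_k(D\times(0,1))/\beta$. This is less than $\frac45$ for large
$k$. Since $\HH(\Sing v_k)=0$, there is $s_k\in(0,\frac56)$ such that $D\times\{s_k\}$
does not meet $\Sing v_k$ and
\begin{equation}\label{sun}
\mu_k(D\times(s_k,s_k+t))\le\beta t\qquad\text{for }0<t\le\tfrac16 .
\end{equation}
We may assume that $s_k\to s_\infty$.

\smallskip\noindent
\emph{Step 4. A limit in a half-space.} Write $\varrho(z)=z_3-s_k$. Call $z$ a
\emph{candidate} if $\varrho(z)>0$ and $z$ is the centre of a core of $v_k$ of radius at
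most $\varrho(z)/2$. Every point $(0,s_\infty+t)$ with $t>0$ lies in $Z$. So there are
candidates $z_k^0\to(0,s_\infty)$. Put $K_k=\varrho(z_k^0)^{-1/2}$, so that
$K_k\to\infty$.

Starting from $z^0_k$, pass from a candidate $z$ to a candidate $\tilde z$ with
\[
|\tilde z-z|\le K_k\varrho(z),\qquad\varrho(\tilde z)\le\varrho(z)/2,
\]
as long as there is one. The total displacement is at most
$2\varrho(z_k^0)^{1/2}\to0$. If the process did not stop, cores of $v_k$ would shrink
to a point of $D\times\{s_k\}$, contrary to \eqref{nocore}. Let $z_k$ be the last
candidate.

Rescale $v_k$ about $(z_k',s_k)$ by the factor $\varrho(z_k)$. By \eqref{sun}, this
produces a limit on $U=\{y_3>0\}$, which we again denote by $(\mu,\nu,\sigma,Z)$. It
satisfies
\begin{equation}\label{half}
\nu(\{0<y_3<t\})\le\beta t\ \text{ for all }t>0,\qquad
(0,0,1)\in Z\subset\{y_3\ge\tfrac12\}.
\end{equation}
Indeed, the rescaled cores centred at $(0,0,1)$ have radius at most $\frac12$. They lie
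in a compact subset of $U$, so their radii tend to $0$. Cores shrinking to a point with
$0<y_3<\frac12$ would give candidates with which the process could be continued.

\smallskip\noindent
\emph{Step 5. Counting crossings.} Extend $\sigma$ by zero, so that $\dv\sigma=0$ in
$\R^3$. Let $Z_s=Z\cap\{y_3=s\}$. By the coarea formula and \eqref{half},
\begin{equation}\label{coarea}
\int_0^t\sum_{y\in Z_s}\theta(y)\,ds\le\beta t .
\end{equation}
For almost every $s$, the set $Z_s$ is finite, and $\tau_3\ne0$ and $\theta\ge\theta_*$
at each of its points. Test $\dv\sigma=0$ with $\zeta(y_3)\phi(y)$ and use the coarea
formula again. For almost every $s$ and all $\phi\in C^1_c(\R^3;\R^3)$, we find
\begin{equation}\label{slice}
\int_{\{y_3<s\}}\nabla_\beta\phi^\alpha\,d\sigma_{\alpha\beta}
=\sum_{y\in Z_s}\sign(\tau_3(y))\,\xi(y)\cdot\phi(y).
\end{equation}
The measure on the left is finite. Let $\chi$ be a cut-off function equal to $1$ near
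$0$.

Take $\phi=\chi(y/R)e$ with $e\in\R^3$, and let $R\to\infty$. This gives
$\sum_{Z_s}\sign(\tau_3)\xi=0$. Since $\xi\ne0$, the set $Z_s$ is not a single point.
If $Z_s$ is empty, take $\phi=\chi(y/R)y$. Since $\tr\sigma=\nu$, we get
$\nu(\{y_3<s\})=0$, which is false for $s>1$.

Thus $Z_s$ has at least two points for almost every $s>1$, and \eqref{coarea} gives
\[
2\theta_*(t-1)\le\tfrac53\theta_*t\qquad\text{for all }t>1 .
\]
This is a contradiction for $t>6$.
\end{proof}

\section{The concentration set and Proof of Theorem A}

Frame indifference has not been used so far. It enters through the following weak form
of Ericksen's identity \cite{Er}.

\begin{lemma}\label{torque}
Let $u\in H^1_{loc}(\Omega;S^2)$ have molecular field $h$. For every skew matrix $A$
and every $\psi\in C^1_c(\Omega)$,
\begin{equation}\label{ang}
\int\psi\,A_{\alpha\beta}T_{\alpha\beta}(u)\,dx
=\int\big(W_{p^i_\alpha}(u,\nabla u)(Au)^i\,\nabla_\alpha\psi+\psi\,h\cdot Au\big)\,dx .
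\end{equation}
\end{lemma}

\begin{proof}
For $R\in SO(3)$ we have $W(Ru,RpR^T)=W(u,p)$. Take $R=e^{tA}$ and differentiate at
$t=0$. Since $\tr A=0$,
\[
W_u\cdot Au+W_p:(Ap)=W_p:(pA)=-A_{\alpha\beta}T_{\alpha\beta}.
\]
The field $\psi Au$ is orthogonal to $u$. Inserting it in \eqref{EL} gives \eqref{ang}.
\end{proof}

The left side of \eqref{ang} is quadratic in $\nabla u$, but the right side is linear
in $(\nabla u,h)$. Note also that \eqref{stat} is not assumed in Lemma \ref{torque}.
This matters, because we do not know \eqref{stat} for weak limits.

We shall also use the following consequence of the Cauchy--Schwarz inequality and the
Riesz representation theorem. Suppose that $f_k^2\,dx\wto\omega$ and
$g_k^2\,dx\wto\nu$, and that vector fields $X_k$ satisfy $|X_k|\le\Lambda|f_k||g_k|$.
Then, along a subsequence,
\begin{equation}\label{CS}
X_k\,dx\wto X\nu\qquad\text{with}\qquad|X|^2\nu\le\Lambda^2\omega .
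\end{equation}

\begin{proof}[Proof of Theorem A]
Pass to a subsequence such that $u_k\to u$ weakly in $H^1_{loc}$ and almost everywhere,
$h_k\wto h$, $|h_k-h|^2dx\wto\omega$, and \eqref{split} holds with $v_k=u_k$ and
$q_k=\nabla u_k$. Put $\mu=W(u)\,dx+\nu$ and $d_k=\nabla u_k-\nabla u$. Since
$a|d_k|^2\le W(u_k,d_k)$, we may assume by \eqref{CS} that
\[
-(h_k-h)\cdot d_k\,dx\wto H\nu,\qquad a|H|^2\nu\le\omega .
\]
As $\omega(\Omega)\le\liminf\|h_k\|_{L^2}^2-\|h\|^2_{L^2}$, the inequality in (iii)
holds. Passing to the limit in \eqref{stat}, we obtain
\begin{equation}\label{bal0}
\dv(T(u)\,dx+\sigma)=-h\cdot\nabla u+H\nu .
\end{equation}

Let $\Omega\setminus\Sigma$ be the open set of points having a neighbourhood on which
$u_k$ is bounded in $H^2$ for large $k$. There $u_k\to u$ in $H^1_{loc}$, so $\nu$ is
concentrated on $\Sigma$. By Theorem \ref{eps}, every $x\in\Sigma$ satisfies
\[
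\mu(\overline{B_r(x)})\ge\e_0r/2
\]
whenever $\overline{B_r(x)}\subset\Omega$ and $r\sup_k\|h_k\|^2_{L^2}\le\e_0/2$. Hence
$\HH(\Sigma)\le C\mu(\Omega)<\infty$. Moreover,
$\liminf r^{-1}\nu(B_r(x))\ge\e_0/2$ at $\HH$-almost every $x\in\Sigma$, since
$W(u)\in L^1$. By \eqref{bal0} and Lemma \ref{rect}, the set $\Sigma$ is countably
$1$-rectifiable and
\begin{equation}\label{xi}
\sigma=\xi\otimes\tau\,\HH\res\Sigma,\qquad\nu=\theta\,\HH\res\Sigma,\qquad
\theta=\xi\cdot\tau\ge\e_0/4 .
\end{equation}
This proves (ii) with $\theta_0=\e_0/4$.

Clearly $h\cdot u=0$. By the $H^2$ bounds, $u$ satisfies \eqref{EL} in
$\Omega\setminus\Sigma$. Let $\phi$ be any test field for \eqref{EL} in $\Omega$. The
compact set $\Sigma\cap\spt\phi$ has finite length, and hence zero $2$-capacity
\cite[Section 4.7]{EG}. So there are Lipschitz functions $0\le\eta_j\le1$, vanishing
near this set, with $\eta_j\to1$ almost everywhere and $\nabla\eta_j\to0$ in $L^2$.
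Testing with $\eta_j\phi$ and letting $j\to\infty$ gives \eqref{EL} for $\phi$. This
proves (i).

Lemma \ref{torque} now applies both to $u_k$ and to $u$. The right side of \eqref{ang}
for $u_k$ converges to the right side for $u$, because $\nabla u_k$ and $h_k$ converge
weakly and their coefficients converge strongly in $L^2$. Therefore
$A_{\alpha\beta}\sigma_{\alpha\beta}=0$ for every skew $A$. So $\xi\otimes\tau$ is
symmetric, which by \eqref{xi} means that $\xi=\theta\tau$. Together with \eqref{bal0},
this proves (iii).

In $\Omega\setminus\Sing u$ the map $u$ satisfies \eqref{stat}. Subtracting this from
\eqref{balance} gives $\dv(\tau\otimes\tau\,\nu)=H\nu$ there, so $H$ is the generalized
curvature. If $h_k\to h$ in $L^2$, then $\omega=0$ and $H=0$. Allard and Almgren
\cite{AA} proved that a stationary $1$-varifold whose density has a positive lower
bound is, outside a closed set of zero length, locally a straight segment with constant
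density. We apply this in $\Omega\setminus\Sing u$. In that set $\Sigma=\spt\nu$,
because $W(u)\,dx$ has zero $1$-density at each of its points. This proves (iv).
\end{proof}

\begin{remark}
For smooth solutions $(u,v)$ of the Ericksen--Leslie system of \cite{HX} in three
dimensions, the molecular field is $\partial_tu+v\cdot\nabla u$. The energy law bounds
it in $L^2$ of space-time. By Fatou's lemma, Theorem A applies at almost every time to
a subsequence of any sequence of such solutions with bounded energy and dissipation.
\end{remark}

\section{The liquid crystal flow and Proof of Theorem B}

At a given time, Theorem A applies only along subsequences which depend on that time.
The next two lemmas remove this dependence.

\begin{lemma}\label{meas}
Let $g_k\ge0$ be bounded in $L^1(0,t_0)$, and let $f_k$ be measurable with
$|f_k|^2\le C(1+g_k)$. Suppose that for almost every $t$ there is a number $f(t)$ such
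that $f_k(t)\to f(t)$ along every subsequence on which $g_k(t)$ is bounded. Then
$f_k\to f$ in $L^1(0,t_0)$.
\end{lemma}

\begin{proof}
By Fatou's lemma, $g=\liminf g_k$ is integrable. Let $k_j(t)$ be the least $k\ge j$
with $g_k(t)\le g(t)+1$. Then $f(t)=\lim_jf_{k_j(t)}(t)$, so $f$ is measurable and
$|f|^2\le C(2+g)$. For each $N$, dominated convergence gives
$(f_k-f)1_{\{g_k\le N\}}\to0$ in $L^1$. The set $\{g_k>N\}$ has measure at most $C/N$.
By the Cauchy--Schwarz inequality, the integral of $|f_k-f|$ over it is at most
$CN^{-1/2}$.
\end{proof}

\begin{lemma}\label{slices}
For $t\in(0,t_0)$, let $u_k(t)$ be admissible with molecular field $h_k(t)$ and
uniformly bounded energy. Suppose that $u_k(t)\to u(t)$ in $L^2_{loc}$ for every $t$,
and that $h_k\wto h$ in $L^2(\Omega\times(0,t_0))$. Then $u(t)$ has molecular field
$h(t)$ for almost every $t$.
\end{lemma}

\begin{proof}
Put $g_k(t)=\|h_k(t)\|^2_{L^2}$. If $\liminf g_k(t)<\infty$, then by Theorem A the map
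$u(t)$ has a molecular field $\tilde h(t)$. Since molecular fields are unique,
$h_k(t)\wto\tilde h(t)$ along every subsequence on which $g_k(t)$ is bounded. Apply
Lemma \ref{meas} to $f_k(t)=\int h_k(t)\cdot\psi\,dx$, with $\psi$ in a countable dense
subset of $L^2$. It follows that $\tilde h(t)=h(t)$ for almost every $t$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Along a subsequence, $u_k\to u$ in $C([0,t_0];L^2_{loc})$ and
$\partial_tu_k\wto\partial_tu$ in $L^2$. By Lemma \ref{slices}, $u$ is a weak solution
of \eqref{flow}.

Let $\mu_t^k=W(u_k(t))\,dx$. Testing \eqref{EL} with $\phi\,\partial_tu_k$ gives
\begin{equation}\label{loc}
\mu^k_{t_2}(\phi)-\mu^k_{t_1}(\phi)=-\int_{t_1}^{t_2}\!\!\int
\big(\phi|\partial_tu_k|^2+\partial_tu_k^i\,W_{p^i_\alpha}(u_k,\nabla u_k)
\nabla_\alpha\phi\big)\,dx\,dt .
\end{equation}
So for each $\phi\in C_c^1(\Omega)$ the functions $t\mapsto\mu_t^k(\phi)$ have
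uniformly bounded variation. By Helly's theorem and a diagonal argument, we may assume
that $\mu^k_t\wto\mu_t$ for every $t$. With $d_k=\nabla u_k-\nabla u$, the measure
$\nu_t=\mu_t-W(u(t))\,dx$ is the limit of $W(u_k,d_k)(t)\,dx$. By dominated
convergence,
\begin{equation}\label{st}
W(u_k,d_k)\,dx\,dt\wto d\nu_t\,dt .
\end{equation}

Put $g_k(t)=\|\partial_tu_k(t)\|^2_{L^2}$. For almost every $t$ we have
$\liminf g_k(t)<\infty$, and Theorem A gives the asserted form of $\nu_t$. The tangent
$\tau$ is determined by $\nu_t$ up to sign. Hence
\[
T(u_k(t))\,dx\wto T(u(t))\,dx+\tau\otimes\tau\,\nu_t
\]
along every subsequence on which $g_k(t)$ is bounded. By Lemma \ref{meas}, the same
convergence holds for the whole sequence in the sense of distributions on
$\Omega\times(0,t_0)$.

We may assume that $|\partial_tu_k-\partial_tu|^2dx\,dt\wto\omega$. By \eqref{st} and
\eqref{CS}, along a further subsequence,
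\begin{align*}
-(\partial_tu_k-\partial_tu)\cdot d_k\,dx\,dt&\wto H\,d\nu_t\,dt,\\
-(\partial_tu^i_k-\partial_tu^i)\,W_{p^i_\alpha}(u_k,d_k)\,dx\,dt&\wto
V_\alpha\,d\nu_t\,dt,
\end{align*}
where $c\,(|H|^2+|V|^2)\,d\nu_t\,dt\le\omega$. Passing to the limit in \eqref{stat}
gives \eqref{balt} in space-time, and therefore for almost every $t$.

Finally we pass to the limit in \eqref{loc}. The measures $|\partial_tu_k|^2dx\,dt$
converge to $|\partial_tu|^2dx\,dt+\omega$, and we use lower semicontinuity on
$\Omega\times(t_1,t_2)$. The measures
$\partial_tu_k^iW_{p^i_\alpha}(u_k,\nabla u_k)\,dx\,dt$ converge to
\[
\partial_tu^i\,W_{p^i_\alpha}(u,\nabla u)\,dx\,dt-V_\alpha\,d\nu_t\,dt .
\]
Their mass on a time interval of length $\delta$ is $O(\sqrt\delta)$, uniformly in $k$,
so their integrals against $\nabla_\alpha\phi$ over $(t_1,t_2)$ converge. This proves
\eqref{brakke}.
\end{proof}

\section{The relaxed energy and Proof of Theorem C}

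We recall one classical fact. In a chart of $S^2$, equation \eqref{EL} is a strongly
elliptic system in divergence form with quadratic growth. Hence a H\"older continuous
solution with bounded $h$ belongs to $C^{1,\alpha}_{loc}\cap H^2_{loc}$, and it is real
analytic if $h=0$ (see \cite[Chapter VI]{G} and \cite{HKL1}).

Let $g\in H^1(\partial B_s;S^2)$. A \emph{smooth filling} of $g$ is a map
$f\in C^\infty\cap H^1(B_s;S^2)$ such that $f(\rho\,\cdot)\to g$ in $H^1(\partial B_s)$
as $\rho\uparrow1$. For balls with another centre, the dilation is taken about that
centre.

\begin{lemma}\label{decay}
For every $\gamma>0$ there is $\e(\gamma)>0$, depending only on $\gamma$ and the Frank
constants, with the following property. Let $u\in H^1(\Omega;S^2)$, let
$\mu\ge W(u)\,dx$ be a Radon measure and let $K\ge0$. Suppose that for every ball
$B_r(x)\Subset\Omega$, and all $s\in(0,r)$ outside a set of measure at most
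$\mu(B_r(x))/\gamma$,
\begin{equation}\label{comp}
\mu(B_s(x))\le E(f;B_s(x))+Ks^3
\end{equation}
for every smooth filling $f$ of $u|_{\partial B_s(x)}$. If
$\liminf_{r\to0}r^{-1}\mu(B_r(x_0))<\e(\gamma)$, then there are $C_1,\alpha>0$ such that
$\mu(B_\rho(y))\le C_1\rho^{1+\alpha}$ for all $y$ near $x_0$ and all small $\rho$.
\end{lemma}

\begin{proof}
Put $\Phi(y,r)=r^{-1}\mu(B_r(y))+\sqrt K\,r$. It suffices to find
$\kappa\in(0,\frac14)$ and $\e'>0$, independent of $K$, such that
\begin{equation}\label{dec}
\Phi(y,r)\le\e'\quad\Longrightarrow\quad\Phi(y,\kappa r)\le\tfrac12\Phi(y,r).
\end{equation}
Indeed, the lemma then follows by iteration, with $\e(\gamma)=\e'/4$.

Fix $\kappa$, to be chosen below, and suppose that \eqref{dec} fails along a sequence
with $\Phi(y_j,r_j)=\delta_j\to0$. For large $j$ there is $s_j\in(r_j/2,r_j)$ for which
\eqref{comp} holds and the trace of $u_j$ on $\partial B_{s_j}(y_j)$ has Dirichlet
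integral at most $C\delta_j$. Rescale $B_{s_j}(y_j)$ to $B_1$ and let $g_j$ be the
trace. Then $\mu_j(B_1)\le2\delta_j$, and
\[
\mu_j(B_1)\le E(f;B_1)+\delta_j^2\qquad\text{for all smooth fillings $f$ of }g_j .
\]

Let $b_j$ be the mean of $u_j$ over $B_1$. Along a subsequence, $b_j\to b\in S^2$ and
$w_j=(u_j-b_j)/\sqrt{\delta_j}\wto w$ in $H^1(B_1)$, with $b\cdot\nabla w=0$. Let $P_j$
and $P$ be the harmonic extensions of $g_j$ and of the trace of $w$. The traces of
$w_j$ are bounded in $H^1(\partial B_1)$, so
\[
(P_j-b_j)/\sqrt{\delta_j}\to P\qquad\text{strongly in }H^1(B_1).
\]
Moreover, $H^1(\partial B_1)$ embeds in $BMO$. Therefore (see \cite{BN})
\[
0\le1-|P_j|\le C\|g_j\|_{BMO}\le C\sqrt{\delta_j}\qquad\text{in }B_1 .
\]

Let $\psi\in C^\infty_c(B_1;b^\perp)$. For large $j$, the map
\[
f_j=\frac{P_j+\sqrt{\delta_j}\,\psi}{|P_j+\sqrt{\delta_j}\,\psi|}
\]
is a smooth filling of $g_j$, and $\nabla f_j/\sqrt{\delta_j}\to\nabla(P+\psi)$ in
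$L^2$. Write $Q(z)=\int_{B_1}W(b,\nabla z)$. By lower semicontinuity,
\[
Q(w)\le\liminf\delta_j^{-1}\mu_j(B_1)\le\limsup\delta_j^{-1}\mu_j(B_1)\le Q(P+\psi).
\]
By density this holds for all $\psi\in H^1_0(B_1;b^\perp)$, and in particular for
$\psi=w-P$. Thus $w$ minimizes $Q$ under variations orthogonal to $b$, and
$\delta_j^{-1}\mu_j(B_1)\to Q(w)\le2$. Lower semicontinuity on
$B_1\setminus B_{2\kappa}$ and the interior estimate for elliptic systems with constant
coefficients now give
\[
\limsup\delta_j^{-1}\mu_j(B_{2\kappa})\le\int_{B_{2\kappa}}W(b,\nabla w)\le C_0\kappa^3,
\]
where $C_0$ depends only on the Frank constants. In the original variables,
\[
\Phi(y_j,\kappa r_j)\le(C_0\kappa^2+\kappa+o(1))\,\delta_j .
\]
This is a contradiction if $C_0\kappa^2+\kappa<\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\mu=W(u)\,dx+\gamma|L|$. We verify the hypothesis of Lemma \ref{decay} with $K=0$.
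Let $B_r=B_r(x)\Subset\Omega$. The radii $s<r$ for which $\partial B_s$ meets $S$ form a
set of measure at most $\HH(S\cap B_r)\le\mu(B_r)/\gamma$. For almost every other $s$,
the trace $g$ of $u$ belongs to $H^1(\partial B_s)$, and slicing as in \eqref{slice}
gives
\[
\int_{B_s}\nabla\zeta\cdot(D(u)\,dx+4\pi\,dL)=\int_{\partial B_s}\zeta\,J(g)\,d\mathcal H^2
\qquad\text{for all }\zeta\in C_c^\infty(\Omega).
\]
Here $J(g)$ is the Jacobian of $g$, which is the normal component of $D(u)$.

Let $f$ be a smooth filling of $g$. Then $\dv D(f)=0$ in $B_s$. Integrating by parts on
$B_{\rho s}$ and letting $\rho\uparrow1$, we see that $\int_{B_s}\nabla\zeta\cdot D(f)$
equals the same boundary integral. So replacing $(u,L)$ by $(f,0)$ in $B_s$ produces a
pair, and minimality gives \eqref{comp}.

Define
\[
\Sigma=\{x\in\Omega:\ \liminf_{r\to0}r^{-1}\mu(B_r(x))\ge\e(\gamma)\}.
\]
By Lemma \ref{decay}, $\Omega\setminus\Sigma$ is open and $\mu$ has zero $1$-density at
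each of its points. Since $|L|$ has positive $1$-density $|L|$-almost everywhere, $L$
vanishes on $\Omega\setminus\Sigma$. By Morrey's lemma, $u$ is locally H\"older
continuous there. At $\HH$-almost every point outside $S$, both $W(u)\,dx$ and $|L|$
have zero $1$-density. Hence $\HH(\Sigma\setminus S)=0$. In particular, $\Sigma$ is
countably $1$-rectifiable and $\HH(\Sigma)\le|L|(\Omega)$.

The variations $(u+t\psi)/|u+t\psi|$, with $\psi\in C_c^\infty(\Omega;\R^3)$ and $t$
small, do not change $\dv D(u)$ (see \cite{BBC}). Therefore $u$ satisfies \eqref{EL}
with $h=0$, and it is real analytic in $\Omega\setminus\Sigma$.

In $\Omega\setminus\Sing u$ the map $u$ is smooth, so $\dv D(u)=0$ and $L$ has no
boundary. Adding a compactly supported integral cycle to $L$ again produces a pair.
Thus $L$ is a locally mass minimizing integral $1$-cycle in this open set. Such a
current is a locally finite sum of straight segments.
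\end{proof}

\section{Appendix: An example and the time-discrete flow}

We first recall that $\Sigma$ in Theorem A can have positive length for all Frank
constants. In cylindrical coordinates $(r,\varphi,x_3)$, consider
\[
u=(\sin\chi(r)\cos\varphi,\ \sin\chi(r)\sin\varphi,\ \cos\chi(r)),
\]
where $\chi$ increases from $0$ to $\pi$ and solves
\[
r\chi'=\frac{\sqrt{k_1}\,\sin\chi}{\sqrt{k_1\cos^2\chi+k_3\sin^2\chi}} .
\]
This is the escaped line of Cladis and Kl\'eman \cite{CK}, continued to all $r$. It is
a smooth equilibrium in $\R^3$. Since $\chi\sim c_1r$ as $r\to0$ and
$\pi-\chi\sim c_2/r$ as $r\to\infty$, its energy $\theta$ per unit length is finite. The
equilibria $u(kx)$ converge weakly to a constant, and their energies converge to
$\theta\,\HH$ on the $x_3$-axis.

Next, take $\e_*=\e(1)$ from Lemma \ref{decay}. Let $\Omega$ be a bounded Lipschitz
domain, let $\bar u\in H^1(\Omega;S^2)$ and let $\delta\in(0,\infty]$. Suppose that $u$
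minimizes
\begin{equation}\label{mm}
E(w;\Omega)+\frac1{2\delta}\int_\Omega|w-\bar u|^2\,dx
\end{equation}
among $S^2$-valued maps $w$ with the trace of $\bar u$. Then $u$ is admissible. Indeed,
outer variations give \eqref{EL}, with $h$ the part of $(u-\bar u)/\delta$ orthogonal to
$u$. Inner variations give \eqref{stat}. Finally, \eqref{comp} holds with
$\mu=W(u)\,dx$ and $K=C/\delta$. So $u$ is H\"older continuous, and hence of class
$H^2$, near every point $x$ with $\liminf_{r\to0}\Theta(x,r)<\e_*$. This is \eqref{R}.

Theorem A therefore yields the force balance \eqref{balt} for arbitrary initial data.

\begin{proposition}
Let $\Omega$ be a bounded Lipschitz domain and $u_0\in H^1(\Omega;S^2)$. There are a
weak solution $u$ of \eqref{flow} in $\Omega\times(0,\infty)$, with initial and boundary
values $u_0$, and a function $g$ with $\int_0^\infty g\,dt\le2E(u_0;\Omega)$, such that
the following holds for almost every $t$. The set $\Sing u(t)$ lies in a relatively
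closed, countably $1$-rectifiable set $\Sigma_t$ of finite length, and \eqref{balt}
holds for some $\nu_t=\theta_t\,\HH\res\Sigma_t$ and $H$ with
\[
\theta_t\ge\theta_0,\qquad E(u(t);\Omega)+\nu_t(\Omega)\le E(u_0;\Omega),\qquad
\|\partial_tu\|_{L^2}^2+a\int|H|^2d\nu_t\le g(t).
\]
\end{proposition}

\begin{proof}
Let $\delta=1/k$ and $u^0=u_0$, and let $u^n$ minimize \eqref{mm} with
$\bar u=u^{n-1}$. Comparison with $u^{n-1}$ gives
\[
E(u^N;\Omega)+\frac1{2\delta}\sum_{n=1}^N\|u^n-u^{n-1}\|^2_{L^2}\le E(u_0;\Omega).
\]
Put $u_k(t)=u^n$ for $(n-1)\delta<t\le n\delta$, and let $h_k(t)$ be its molecular
field. Along a subsequence, $u_k(t)\to u(t)$ in $L^2$, locally uniformly in $t$, and the
difference quotients converge weakly in $L^2$ to $\partial_tu$. Since
$\partial_tu\cdot u=0$, also $h_k\wto\partial_tu$. By Lemma \ref{slices}, $u$ solves
\eqref{flow}.

Let $g(t)=\liminf\|h_k(t)\|^2_{L^2}$. By Fatou's lemma,
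$\int_0^\infty g\,dt\le2E(u_0;\Omega)$. For almost every $t$, apply Theorem A along a
subsequence on which $\|h_k(t)\|^2_{L^2}\to g(t)$.
\end{proof}

\end{document}
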